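\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}
\title{On the breaking of isotropy in the wave turbulence of capillary waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Zakharov--Filonenko spectrum $|k|^{-17/4}$ is usually regarded as the universal state of capillary wave turbulence. We prove that it is neither stable nor unique once radial symmetry is dropped. First, every localized perturbation with nonzero momentum drives the solution of the full kinetic equation out of a fixed neighborhood of this spectrum, within a time that does not depend on the size of the perturbation. Second, the equation has a stationary solution $|k|^{-17/4}\Phi(\theta)$ with $\Phi$ positive and not constant. A spectrum of this form was recently observed in numerical simulations.
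\end{abstract}

\tableofcontents

\section{Introduction}

In weak turbulence theory, the density $f(t,k)\ge0$ of capillary waves with wavenumber $k\in\RR^2$ on a deep fluid obeys, in the range of scales where viscosity is negligible,
\begin{equation}\label{WKE}
\partial_tf=Q[f]+F .
\end{equation}
Here $F$ is an external source, and the three-wave collision operator is (cf. \cite{ZF,PZ,NT})
\begin{gather*}
Q[f](k)=\iint\big[R_{k,k_1,k_2}-R_{k_1,k,k_2}-R_{k_2,k,k_1}\big]\,dk_1dk_2,\\
R_{k,k_1,k_2}=4\pi|V_{k,k_1,k_2}|^2\delta(k-k_1-k_2)\delta(\cE_k-\cE_{k_1}-\cE_{k_2})(f_1f_2-ff_1-ff_2).
\end{gather*}
With unit surface tension, $\cE_k=|k|^{3/2}$ and
\[
V_{k,k_1,k_2}=\frac{\sqrt{\cE_k\cE_{k_1}\cE_{k_2}}}{8\pi\sqrt2}\Big(\frac{L_{k_1,k_2}}{|k|\sqrt{|k_1||k_2|}}-\frac{L_{k,-k_1}}{|k_2|\sqrt{|k||k_1|}}-\frac{L_{k,-k_2}}{|k_1|\sqrt{|k||k_2|}}\Big),
\]
where $L_{k,k'}=k\cdot k'+|k||k'|$. Zakharov and Filonenko \cite{ZF} discovered that
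\[
f_*(k)=|k|^{-17/4}
\]
satisfies $Q[f_*]=0$ and carries a constant flux of energy to high frequencies. As in Kolmogorov's theory of fluids, one expects the small scales to forget how the waves were generated, to become isotropic, and to settle on a multiple of $f_*$.

The mathematical study of the equation began with Nguyen and Tran \cite{NT}, who constructed global radial solutions in the presence of viscosity. Local solutions without symmetry were obtained by Wang \cite{W1}; see \cite{DIP} for other kinetic equations of water waves. The energy cascade was established for a radial acoustic three-wave equation in \cite{ST}. For the four-wave equation of the cubic Schr\"odinger model, stability of a Kolmogorov--Zakharov spectrum was proved in \cite{CDG,W2}. These results on cascades and stability all assume that $f$ is radial.

Physicists have long had reasons to doubt that assumption. Kats and Kontorovich \cite{KK} found stationary linear corrections to Kolmogorov--Zakharov spectra that carry a flux of momentum. For capillary waves the correction is $f_*|k|^{1/2}\cos\theta$, which overtakes $f_*$ at high frequency. The linear theory of Falkovich and Shafarenko \cite{FS} and of Balk and Zakharov \cite{BZ} predicts a ``structural instability'' associated with such modes; see \cite[Chapter 4]{ZLF}, and \cite{VVSF} for shallow water. Very recently, Kochurin and Korotkevich \cite{KoKo} simulated the kinetic equation with anisotropic data. They saw no return to isotropy, but rather a seemingly stationary state $|k|^{-17/4}\Phi(\theta)$ with a strongly peaked profile $\Phi$.

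In this paper we prove the nonlinear instability of $f_*$ and the existence of an anisotropic stationary spectrum, for the exact kernel $V$. To our knowledge, neither had been established before.

\subsection{Main results}

Write $f^\pm(k)=\frac12(f(k)\pm f(-k))$, and set
\[
P[f]=\int k\,f^-(k)\,dk,\qquad \cI[f]=\int|k|^{15/4}|f^-(k)|^2\,dk .
\]
The vector $P[f]$ is the momentum. If $f/f_*$ is bounded, the collision integral converges absolutely, and so does $P[f]$ when $\cI[f]<\infty$. For such $f$, equation \eqref{WKE} is understood in time-integrated form for a.e.\ $k$.

\begin{theorem}\label{Thm:Inst}
There are constants $\eps_0,C_0>0$, and for each $M\ge1$ a constant $c_M>0$, with the following property. Let $K\ge0$, and let $\kappa$ be a bounded positive measurable function on $[0,T]$. Let $f$ solve \eqref{WKE} on $[0,T]$, with $F(t,k)=F(t,-k)$ and initial datum $f_0$ such that $\cI[f_0]<\infty$. If
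\begin{equation}\label{close}
0\le f\le M\kappa(t)f_*\ \text{ for all }k,\qquad \Big|\frac{f^+(t,k)}{\kappa(t)f_*(k)}-1\Big|\le\eps_0\ \text{ for }|k|\ge K,
\end{equation}
then
\begin{equation}\label{lifespan}
\min\Big\{\int_0^T\kappa\,dt,\ c_MK^{-3/4}\Big\}\;|P[f_0]|^6\le C_0\,\cI[f_0]^3 .
\end{equation}
\end{theorem}

Both sides of \eqref{lifespan} are homogeneous of degree six in $f_0^-$, so the size of the asymmetry plays no role. Moreover, $\cI^3/|P|^6$ is multiplied by $\Lambda^{-3/4}$ when $f_0^-/f_*$ is dilated by $\Lambda$. This gives the following.

\begin{corollary}
Let $\varphi\in C_c^\infty(\RR^2\setminus\{0\})$ satisfy $\int k\varphi f_*\,dk\ne0$, and let $F$ be even in $k$.

i. There is a time $T_\varphi$ such that, for every $\delta>0$, no solution with datum $(1+\delta\varphi)f_*$ satisfies $|f/f_*-1|\le\eps_0$ on $[0,T_\varphi]\times\RR^2$.

ii. Let $M,K,T,\kappa$ be given, and let $g$ be any even datum, for instance a radial one of finite energy. If $\Lambda$ is large enough, then for every $\delta>0$, no solution with datum $g+\delta\varphi(k/\Lambda)f_*$ satisfies \eqref{close} on $[0,T]$.
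\end{corollary}

Our second result shows that $f_*$ has a competitor with the same exponent.

\begin{theorem}\label{Thm:Aniso}
There is a continuous, strictly positive, even and \emph{non-constant} function $\Phi$ on $\TT=\RR/2\pi\mathbb Z$ such that $f(k)=|k|^{-17/4}\Phi(\arg k)$ satisfies $Q[f](k)=0$ for all $k\neq0$. The collision integrals converge absolutely.
\end{theorem}

\begin{remark}
Theorem \ref{Thm:Inst} rules out solutions that stay near $f_*$, however they are constructed. It does not describe what happens afterwards. The energy flux of the solution in Theorem \ref{Thm:Aniso} is the same through all circles $|k|=\rho$, but we do not determine its sign (Remark \ref{Rem:flux}). We do not claim that this solution is stable, or that its profile is the one computed in \cite{KoKo}.
\end{remark}

Let us describe the proofs. Near $f_*$, the odd part $f^-$ solves a linear equation. We show that this equation dissipates $\cI$, at a rate that controls the momentum through an inequality of Nash type. On the other hand, a spectrum bounded by $Mf_*$ cannot lose momentum at infinity, because $|k|/\cE_k\to0$. These two facts are incompatible unless \eqref{lifespan} holds. The dissipation is a sign condition on the Mellin symbols of all the odd angular harmonics. We verify it using a closed formula for $V$ on the resonant manifold. The numerical constants that appear can be checked with a pocket calculator.

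Theorem \ref{Thm:Aniso} is not perturbative, since the problem has no small parameter. We show that the equation for $\Phi$ has total degree one, both among even functions and among even $\pi$-periodic functions. The instability of the first harmonic gives the constant solution opposite indices in these two classes, so it cannot be the only solution. The main work is to prevent $\Phi$ from concentrating on a small set of directions.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{Sec:Triads} describes the resonant triads and rewrites the collision operator.
\item Section \ref{Sec:Lin} contains the estimates on the linearized operator.
\item Theorem \ref{Thm:Inst} is proved in Section \ref{Sec:Inst}.
\item Section \ref{Sec:Apriori} gives a priori bounds and compactness for angular profiles.
\item Theorem \ref{Thm:Aniso} is proved in Section \ref{Sec:Aniso}.
\end{itemize}

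\section{Resonant triads and the collision operator}\label{Sec:Triads}

\subsection{The kernel on the resonant manifold}

Identify $\RR^2$ with $\mathbb C$. A resonant triad $k=k_1+k_2$ with $|k_1|\ge|k_2|$ is determined by $k$, an orientation $\pm$, and the number $b=\cE_{k_2}/\cE_k\in(0,\frac12]$. Throughout the paper,
\[
a=1-b,\quad x=a^{1/3},\quad y=b^{1/3},\quad q=y^2,\quad e=x+y,\quad m=a^{17/6},\quad n=b^{17/6}.
\]
Then $k_j=\zeta_jk$, with $\zeta_1=x^2e^{\pm i\theta_1}$, $\zeta_2=y^2e^{\mp i\theta_2}$ and $\zeta_1+\zeta_2=1$. We call $k$ the \emph{top} of the triad and $k_1,k_2$ its \emph{legs}. The angle between the legs is $\alpha=\theta_1+\theta_2$, and
\[
\sin\theta_1=q\sin\alpha,\qquad \cos\theta_1=x^2+q\cos\alpha,\qquad\cos\theta_2=q+x^2\cos\alpha .
\]
The variables $b,y,q,e$ increase together. ``Increasing'' and ``decreasing'' refer to any one of them.

\begin{lemma}\label{Lem:kernel}
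On a resonant triad, $|V|^2=(128\pi^2)^{-1}|k|^{9/2}(ab)^{7/3}v^2$, where
\begin{equation}\label{v}
v=\frac{9e^3(e^3+3e^2+6e+5)}{2(e^2+e+1)^4},\qquad \cos\alpha=\frac{1-x^4-y^4}{2x^2y^2}=\frac12-\frac{3(2e+1)}{2(e^2+e+1)^2}.
\end{equation}
Moreover,
\begin{equation}\label{deriv}
-\frac34\le\frac{d\log v}{de}\le0,\qquad 0<\frac{d\cos\alpha}{de}\le\frac23,\qquad \frac{d\theta_1}{dq}=\frac{1-(y/x)\cos\alpha}{x^2\sin\alpha}.
\end{equation}
In particular $0<\cos\alpha<0.26$, the angle $\theta_1$ increases, the angles $\alpha,\theta_2$ decrease, and $w:=v^2/\sin\alpha\in[0.476,0.72]$.
\end{lemma}

\begin{proof}
Take $|k|=1$. By the law of cosines,
\[
2L_{k_1,k_2}=1-(x^2-y^2)^2,\quad 2L_{k,-k_1}=y^4-(1-x^2)^2,\quad 2L_{k,-k_2}=x^4-(1-y^2)^2 .
\]
We have $8\pi\sqrt{2xy}\,V=xyL_{k_1,k_2}-xL_{k,-k_1}-yL_{k,-k_2}$. Since $x^3+y^3=1$, this equals
\[
\tfrac12\big[x+y+x^5+y^5-2-xy(x^4+y^4)+2x^3y^3\big].
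\]
Substituting $xy=(e^3-1)/(3e)$ turns it into $(e-1)^4(e^3+3e^2+6e+5)/(18e)=(xy)^4v$. The same substitution gives the formula for $\cos\alpha$. Next,
\[
\frac{d\log v}{de}=-\frac{e-1}{e^2+e+1}\Big[\frac{3(e+1)}e-\frac{e^3+3e^2+3e-1}{e^3+3e^2+6e+5}\Big],\qquad \frac{d\cos\alpha}{de}=\frac{9e(e+1)}{(e^2+e+1)^3},
\]
and $4(e^2-1)\le e(e^2+e+1)$. The last formula in \eqref{deriv} comes from differentiating $q^2=1+x^4-2x^2\cos\theta_1$. The bounds on $\cos\alpha$ and $w$ follow by evaluation at $e=1$ and $e=2^{2/3}$.
\end{proof}

Define the finite measure
\[
d\mu=(ab)^{-5/6}w\,db=\gamma v^2\,q^{-3/4}dq,\qquad \gamma=\frac{3a^{-5/6}}{2\sin\alpha},\qquad 0<b\le\tfrac12 .
\]
\emph{Integrals against $d\mu$ always include the average over the two orientations.}

\begin{lemma}\label{Lem:dens}
The images of $\mu$ under $\theta_1$, $\theta_2$ and $\alpha$ have densities in $L^{5/4}$. The densities of $\theta_1$ and $\theta_2$ are comparable to $y^{-3/2}$ and $y^{-1/2}$ respectively. The density of $\theta_1$ is decreasing.
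\end{lemma}

\begin{proof}
By \eqref{deriv}, $d\theta_1/dy\simeq y$ and $-d\alpha/dy\simeq x-y$, so that $-d\theta_2/dy\simeq1$. Since $d\mu\simeq y^{-1/2}dy$, the singularities of the three densities have order $\frac34$ or $\frac12$. With $\eta=(y/x)\cos\alpha<0.26$,
\[
\frac{d\mu}{d\theta_1}=\frac{3a^{-1/6}v^2q^{-3/4}}{2(1-\eta)},\qquad q\frac{d\eta}{dq}=\frac{\eta}{2a}+\frac{y^2}{2x}\Big(1-\frac{y^2}{x^2}\Big)\frac{d\cos\alpha}{de}\le0.26+\frac1{12}.
\]
Thus $q\frac{d}{dq}\log\frac{d\mu}{d\theta_1}\le\frac14-\frac34+\frac{0.344}{0.74}<0$.
\end{proof}

\subsection{The reduced equation}

Let $d\lambda=dk/(2\pi|k|^2)$, a measure invariant under $k\mapsto\zeta k$. For a bounded function $\Phi$ on $\mathbb C\setminus\{0\}$, write $\Phi_j=\Phi(\zeta_jk)$ and
\begin{equation}\label{cQ}
R(k)=\Phi_1\Phi_2-m\Phi\Phi_2-n\Phi\Phi_1,\qquad \cQ[\Phi](k)=\int\big[R(k)-aR(k/\zeta_1)-bR(k/\zeta_2)\big]d\mu .
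\end{equation}

\begin{lemma}
There is a constant $c_*>0$ such that $Q[f_*\Phi]=c_*|k|^{-7/2}\cQ[\Phi]$.
\end{lemma}

\begin{proof}
For fixed $k$ and fixed orientation, $dk_1=d|k_1|\,d|k_2|/\sin\alpha$. By Lemma \ref{Lem:kernel}, the measure $|V|^2\delta\delta\,dk\,dk_1dk_2$ is therefore a constant times $|k|^5(ab)^2w\,db\,dk$. For $f=f_*\Phi$ we have $f_1f_2-ff_1-ff_2=|k|^{-17/2}(ab)^{-17/6}R(k)$. Testing with $\cE_kg(k)$ gives
\begin{equation}\label{weak}
\int|k|^{7/2}Q[f]\,g\,d\lambda=c_*\iint R\,(g-ag_1-bg_2)\,d\mu\,d\lambda .
\end{equation}
It remains to change variables in the last two terms, which is Zakharov's transformation \cite{ZLF}.
\end{proof}

Since $a+b=1$, we have $\cQ[1]=0$. We rescale time so that $c_*=1$, and denote by $\cQ[\cdot,\cdot]$ the symmetric bilinear form of $\cQ$. Let $H_\sigma=L^2(|k|^{-2\sigma}d\lambda)$. The map $\psi\mapsto\psi(\zeta\,\cdot)$ has norm $|\zeta|^\sigma$ on $H_\sigma$, while $a=|\zeta_1|^{3/2}$ and $b=|\zeta_2|^{3/2}$. Hence
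\begin{equation}\label{bil}
\|\cQ[\varphi,\psi]\|_{H_\sigma}\le C\|\varphi\|_{L^\infty}\|\psi\|_{H_\sigma},\qquad0\le\sigma\le1 .
\end{equation}
The same bound holds for each $b$ separately, with absolute values on all terms.

\section{Estimates on the linearized operator}\label{Sec:Lin}

The operator $L=2\cQ[1,\cdot]$ multiplies $|k|^se^{il\theta}$ by the Mellin symbol (cf. \cite{BZ})
\begin{equation}\label{W}
W_l(s)=\int\big[(1-n)u_1+(1-m)u_2-m-n\big]\Big(1-\frac a{u_1}-\frac b{u_2}\Big)d\mu,\qquad u_j=|\zeta_j|^se^{il\arg\zeta_j}.
\end{equation}
Note that $W_{-l}=W_l$. This section is devoted to the following result.

\begin{proposition}\label{Prop:symbol}
i. There is $c>0$ such that $\Re W_l(1+i\tau)\le-c$ for all odd $l$ and all $\tau\in\RR$.

ii. $W_1(0)>0$, and $W_l(0)<0$ for all odd $l\ge3$.
\end{proposition}

Put $A=am$, $B=bn$ and $\phi_j=\arg u_j$. Expanding \eqref{W} gives $-\Re W_l(s)=\int I\,d\mu$, where
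\begin{equation}\label{I}
I=p_0-p_1\cos\phi_1-p_2\cos\phi_2+p_3\cos(\phi_1-\phi_2),\qquad p_0=1+A+B .
\end{equation}
On the line $\Re s=1$, in terms of $r_0=m+n$, $r_1=(1-n)x$ and $r_2=(1-m)y$,
\begin{equation}\label{p}
p_0=r_0+x^2r_1+y^2r_2,\quad p_1=x(r_0+r_1),\quad p_2=y(r_0+r_2),\quad p_3=xy(r_1+r_2).
\end{equation}
The functions $r_0,r_1,p_0,p_1$ decrease, and $r_2$ increases. Table \ref{tab} lists the values that we shall use.

\begin{table}[h]
\centering\small
\begin{tabular}{c|ccccccccccc}
$q$&$x^2$&$m$&$n$&$p_0$&$p_1$&$p_2$&$p_3$&$\theta_1$&$\alpha$&$v^2$&$\gamma$\\\hline
0&1&1&0&2&2&0&0&0&90&.694&1.500\\
.10&.9788&.9130&.0001&1.884&1.882&.297&.318&5.66&80.61&.610&1.562\\
.20&.9394&.7668&.0011&1.698&1.683&.390&.465&11.29&78.11&.558&1.657\\
.25&.9148&.6850&.0028&1.600&1.570&.423&.531&14.12&77.30&.539&1.719\\
.30&.8872&.6013&.0060&1.504&1.454&.452&.596&16.97&76.66&.523&1.790\\
.35&.8567&.5182&.0115&1.413&1.337&.482&.657&19.87&76.15&.510&1.874\\
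.40&.8233&.4376&.0204&1.332&1.222&.515&.714&22.81&75.74&.499&1.973\\
.45&.7870&.3613&.0336&1.262&1.111&.552&.765&25.82&75.43&.490&2.091
\end{tabular}
\caption{\em Rounded values of the functions in \eqref{v} and \eqref{p}. Angles are in degrees.}\label{tab}
\end{table}

Since $v$ decreases and $\gamma$ increases, consecutive rows of the table give
\begin{equation}\label{mu1}
0.87\,q^{-3/4}dq\le d\mu\le1.09\,q^{-3/4}dq\qquad\text{for }q\le0.45 .
\end{equation}
The range $q\ge0.45$ is $0.3018\ldots\le b\le\frac12$. There $0.476\le w\le0.508$, and $(ab)^{-5/6}$ is convex and decreases from $3.660\ldots$ to $3.174\ldots$ Hence
\begin{equation}\label{mu2}
0.29\le\mu(q\ge0.45)\le0.345 .
\end{equation}
Let $J_1,\dots,J_5$ be the five consecutive intervals of length $0.05$ that make up $[0.2,0.45]$. The integrals of $q^{-3/4}$ over them are
\begin{equation}\label{J}
0.153\ldots,\quad0.131\ldots,\quad0.116\ldots,\quad0.104\ldots,\quad0.095\ldots
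\end{equation}

\subsection{The first harmonic}

\begin{lemma}\label{Lem:pos}
There is a nonnegative measure $\mathfrak m$ on $(0,\infty)$ such that
\[
W_1(s)=-\int p_0\,d\mu+\int\rho^s\,\mathfrak m(d\rho),\qquad0\le\Re s\le1 .
\]
\end{lemma}

\begin{proof}
The formula holds with a signed measure $\mathfrak m$, which describes the effect of a perturbation $h(|k|)\cos\theta$ at one frequency $\omega=\cE_k$ on another. In the frequencies $\omega',\omega''$ of the two legs, the triad measure has density proportional to $S=(\omega'\omega'')^2(\omega'+\omega'')^{-4/3}w$.

By homogeneity, take the two frequencies to be $1$ and $z\in(0,1)$. Up to orientation they belong to two triads. The triad $D$ has top $1$ and legs $z$, $1-z$; let $\vartheta$ be the angle between its top and its leg $z$. The triad $\Sigma$ has legs $1$ and $z$, at an angle $\alpha_\Sigma$. Write $f_\omega=\omega^{-17/6}$ and linearize $Q$. Up to positive factors, the effects of $z$ on $1$, and of $1$ on $z$, are
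\begin{gather*}
S_D(f_{1-z}-1)\cos\vartheta-S_\Sigma(1-f_{1+z})\cos\alpha_\Sigma,\\
S_D(f_{1-z}+f_z)\cos\vartheta-S_\Sigma(f_z-f_{1+z})\cos\alpha_\Sigma .
\end{gather*}
So we must prove that
\begin{equation}\label{rho}
\varrho:=\frac{w_\Sigma\cos\alpha_\Sigma}{(1+z)^{4/3}(1-z)^2w_D\cos\vartheta}\le\min\Big\{\frac{f_{1-z}-1}{1-f_{1+z}},\ \frac{f_{1-z}+f_z}{f_z-f_{1+z}}\Big\}.
\end{equation}
The right side is at least $1$, by the convexity of $f_\omega$. With the increasing concave function $Z=(3z^{1/3}-z)/4$,
\[
\frac{\cos\alpha_\Sigma}{\cos\vartheta}=\frac{(1+z)^{4/3}-1-z^{4/3}}{1-(1-z)^{4/3}+z^{4/3}}\le\frac{4+z-3z^{1/3}}{4-z+3z^{1/3}}=\frac{1-Z}{1+Z}\le\exp(-2Z).
\]

Let $z\le\frac25$. Then
\[
0\le e_D-e_\Sigma=(1-z)^{1/3}+z^{1/3}-(1+z^{1/3})(1+z)^{-1/3}\le z^{4/3}/3,
\]
so \eqref{deriv} gives $w_\Sigma/w_D\le\exp(z^{4/3}/2)$. Therefore
\[
\log\varrho\le-\tfrac43\log(1+z)-2\log(1-z)+\tfrac12z^{4/3}-2Z .
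\]
The right side is convex, vanishes at $0$, and equals $-0.18\ldots$ at $\frac25$. So $\varrho\le1$.

Let $z\ge\frac25$. Then $(1-Z)/(1+Z)\le0.377$, $(1+z)^{-4/3}\le0.639$ and $w_\Sigma/w_D\le1.52$, so $(1-z)^2\varrho\le0.37$. After multiplication by $(1-z)^2$, the two quotients in \eqref{rho} are at least
\[
(1-z)^{-5/6}-(1-z)^2\ge0.64\qquad\text{and}\qquad(1-z)^2+\tfrac23z^2\ge0.4 .
\]
This proves \eqref{rho}.
\end{proof}

\begin{lemma}\label{Lem:W11}
$W_1(\frac12)=0$ and $W_1(1)<0$.
\end{lemma}

\begin{proof}
For $l=1$ and $s=\frac12$, the last factor in \eqref{W} is $1-\bar\zeta_1-\bar\zeta_2=0$. For $l=s=1$ we have $u_j=\zeta_j$, and
\[
I=(1-m-2n)U_1-(m-n)U_2,\qquad U_1=xy(x+y)\cos\alpha,\qquad U_2=b(1-y)+x(1-x)q\cos\alpha .
\]

Let $q\le0.3$, so that $y\le0.548$. Concavity in $b$ and the table give $1-m-2n\ge2.35b$ and $1-m\ge2.4b$. From $1-x^4\ge b(4-b)/3$ we get $U_1\ge\frac q2(1+y)(1.278-y)\ge0.56q$. Also $x(1-x)\cos\alpha\le0.26\,b/3$. Hence
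\[
I\ge b\big[1.22q-(1-y)(1-2.4b)\big]\ge-b(1-3.6q),
\]
where the last step uses $1/y+2.4y(1-y)\ge2.38$. By \eqref{mu1}, this range contributes at least
\[
-1.09\int_0^{1/3.6}q^{3/4}(1-3.6q)\,dq>-0.025 .
\]

In the remaining range, $1-m-2n$ is concave in $b$, $m-n$ decreases, and $U_1$ increases. The function $U_2$ increases for $q\le0.45$ and never exceeds $0.133$. On $J_3$, $J_4$, $J_5$ and $\{q\ge0.45\}$ respectively, we find that $I$ is at least
\begin{align*}
0.386\cdot0.177-0.596\cdot0.091&>0,& 0.458\cdot0.198-0.507\cdot0.1013&>0.039,\\
0.521\cdot0.217-0.418\cdot0.111&>0.039,& 0.571\cdot0.233-0.328\cdot0.133&>0.089 .
\end{align*}
By \eqref{mu1}--\eqref{J} these contribute at least $0.039\cdot0.87\cdot0.199+0.089\cdot0.29>0.032$. Thus $\int I\,d\mu>0$.
\end{proof}

By Lemma \ref{Lem:pos}, $\Re W_1(1+i\tau)\le W_1(1)<0$. The same lemma shows that $W_1$ is convex on $[0,1]$, so $W_1(0)\ge2W_1(\frac12)-W_1(1)>0$. This proves Proposition \ref{Prop:symbol} for $l=1$.

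\subsection{Higher harmonics on the line $\Re s=1$}

Here $\phi_1=\psi_1\pm l\theta_1$ and $\phi_2=\psi_2\mp l\theta_2$, with $\psi_j=\tau\log|\zeta_j|$. Set $\chi=1-\cos\phi_1$. Its average over the two orientations is at least $1-|\cos l\theta_1|$.

\begin{lemma}\label{Lem:pointwise}
For all $\phi_1,\phi_2$, we have $I\ge(p_1-\frac34)\chi-\frac23q$ if $q\le0.45$, and $I\ge-\frac18$ if $q\ge0.45$.
\end{lemma}

\begin{proof}
Minimize \eqref{I} in $\phi_2$ and use $\sqrt X\le\rho/2+X/(2\rho)$. For any $\rho>0$,
\begin{equation}\label{amgm}
I\ge p_0-p_1-\frac{(p_3-p_2)^2}{2\rho}-\frac\rho2+\Big(p_1-\frac{p_2p_3}\rho\Big)\chi .
\end{equation}
Let $\Delta=xr_1-r_0=x^2-m-n(1+x^2)$. Then
\[
p_0-p_1=b(1-m)-(1-x)\Delta,\qquad p_3-p_2=y\big(\Delta-(1-x)r_2\big).
\]
We have $0\le\Delta\le\frac{13}{17}(1-m)$, because $x^2-m\ge x^2(1-a^2)\ge2n$ and $1-x^2\ge\frac4{17}(1-m)$. Also $1-x\le0.42b$ and $1-m\le\frac{17}6b$. It follows that
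\[
p_0-p_1\ge\tfrac23b(1-m),\qquad(p_3-p_2)^2\le(\tfrac{13}{17})^2q(1-m)^2\le\tfrac83q\,(p_0-p_1).
\]
Taking $\rho=\frac43q$ in \eqref{amgm}, the first claim reduces to $p_2p_3\le q$. This follows from $p_2+p_3\le2y$, which is equivalent to
\[
y(1+x)-1\le(1-n)\frac{1-x^2}{1-m}.
\]
Both $y(1+x)$ and $(1-x^2)/(1-m)$ increase. For $q\le0.4$, the left side is at most $0.207$ and the right side at least $0.979\cdot\frac4{17}>0.23$. On $J_5$, the corresponding bounds are $0.266$ and $0.966\cdot0.314>0.3$.

For the second claim, take $\rho=p_2p_3/p_1$ in \eqref{amgm}. With \eqref{p} this gives
\[
-2I\le\frac{(r_1-r_0)(r_2-r_0)}{r_1+r_2}+x^2\frac{(r_1-r_0)(r_1-r_2)}{r_0+r_2}-y^2\frac{(r_2-r_0)(r_1-r_2)}{r_0+r_1}.
\]
For $q\ge0.45$ we have $r_0\le r_2\le r_1$, $r_1+r_2\ge1$ and $x^2\le0.787$. Also $r_0+r_2=1+n-(1-m)(1-y)\ge0.749$. Hence $-2I\le1.06\,(r_1-r_0)^2$. Finally $r_1-r_0\le x-m-1.79n\le0.484$, as one sees from the tangent line to this concave function at $b=0.36$. So $-I\le\frac18$.
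\end{proof}

By \eqref{mu2}, the range $q\ge0.45$ always contributes at least $-0.044$ to $\int I\,d\mu$.

\medskip\noindent{\bf The case $l=3$.}
For $q\le0.2$ we have $\theta_1\ge0.978q$, so $1-\cos3\theta_1\ge4.17q^2$. By Lemma \ref{Lem:pointwise}, the orientation average $\bar I$ of $I$ is at least $3.88q^2-\frac23q$. By \eqref{mu1}, this range contributes at least $-0.029$.

On $[0.2,0.45]$, the numbers $P_1=p_1\cos3\theta_1$, $P_2=-p_2\cos3\theta_2$ and $P_3=-p_3\cos3\alpha$ are positive, and
\[
\bar I=p_0-P_1\cos\psi_1+P_2\cos\psi_2-P_3\cos(\psi_1-\psi_2)\ge p_0-P_1\cos\psi_1-|P_2-P_3e^{i\psi_1}| .
\]
Since $|P_2-P_3e^{i\psi_1}|\le|P_2-P_3|+2\sqrt{P_2P_3}\,|\sin\frac{\psi_1}2|$, completing the square gives
\[
\bar I\ge p_0-P_1-|P_2-P_3|-\frac{P_2P_3}{2P_1}.
\]
The functions $p_2$ and $p_3$ increase in this range. Indeed, using $\frac{17}6mb/a\le1-m\le\frac{17}6b$ and $b\le\frac13$,
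\begin{align*}
3b\,\frac{dp_2}{db}&\ge y\big[1-(1-m)(4-5y)\big]>0,\\
3b\,\frac{dp_3}{db}&=(1-m)xy^2\Big(2-\frac ba\Big)+(1-n)x^2y\Big(1-\frac{2b}a\Big)+\frac{17}2bx^2y^2(a^{3/2}-b^{3/2})>0 .
\end{align*}
On an interval $[q',q'']$, the quantity $p_0-P_1$ is at least $p_0(q'')-P_1(q')$. Since $p_0\ge p_1$, it is also at least $p_1(q'')(1-\cos3\theta_1(q'))$. Evaluation at the endpoints now gives the following bounds.
\begin{center}\small
\begin{tabular}{c|ccccc}
&$J_1$&$J_2$&$J_3$&$J_4$&$J_5$\\\hline
$p_0-P_1\ge$&.266&.379&.494&.655&.812\\
$P_1\ge$&1.160&.916&.676&.449&.241\\
$P_2\in$&[.365,\,.417]&[.416,\,.453]&[.443,\,.483]&[.449,\,.505]&[.440,\,.515]\\
$P_3\in$&[.271,\,.329]&[.327,\,.384]&[.383,\,.436]&[.435,\,.485]&[.484,\,.529]\\\hline
$\bar I\ge$&.06&.15&.23&.31&.15
\end{tabular}
\end{center}
By \eqref{mu1} and \eqref{J}, these intervals contribute at least $0.088$. Thus
\[
-\Re W_3(1+i\tau)\ge0.088-0.029-0.044>0.01 .
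\]

\medskip\noindent{\bf The case $l\ge5$.}
The density of $\theta_1$ decreases (Lemma \ref{Lem:dens}). So the layer-cake formula shows that, for every nonincreasing $g\ge0$,
\begin{equation}\label{layer}
\int_0^\Theta\xi_1\,d\theta\ge\int_0^\Theta\xi_2\,d\theta\ \text{ for all }\Theta\quad\Longrightarrow\quad\int g\,\xi_1(\theta_1)\,d\mu\ge\int g\,\xi_2(\theta_1)\,d\mu .
\end{equation}
The mean of $1-|\cos|$ over $[0,Y]$ equals the increasing function $1-\frac{\sin Y}Y$ for $Y\le\frac\pi2$, and it is at least $0.3$ for $Y\ge\frac\pi2$. Let $\theta_0<0.277$ be the value of $\theta_1$ at $q=0.28$; then $1-\frac{\sin5\theta_0}{5\theta_0}<0.3$. Therefore \eqref{layer} applies, for every $l\ge5$, with
\[
\xi_1=1-|\cos l\theta|,\qquad\xi_2=(1-\cos5\theta)\one_{\theta\le\theta_0}+0.3\cdot\one_{\theta>\theta_0},\qquad g=(p_1-\tfrac34)\one_{q\le0.45}.
\]
It remains to integrate $(p_1-\frac34)\xi_2(\theta_1)-\frac23q$ over $q\le0.45$.

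For $q\le0.28$, we have $\theta_1\ge0.973q$. By convexity, $p_1\ge a^{2/3}+a^{19/6}\ge2-\frac{23}6b$. So the integrand is at least
\[
\Xi(q)=\big(\tfrac54-\tfrac{23}6q^{3/2}\big)(11.8q^2-23.4q^4)-\tfrac23q .
\]
Termwise integration gives $\int_0^{0.28}\Xi q^{-3/4}dq>0.142$. The function $\Xi$ is negative only for $q<0.05$. There $\Xi\ge14.1q^2-\frac23q$, so its negative part has weighted integral less than $0.006$. By \eqref{mu1}, this range contributes at least $0.87\cdot0.142-0.22\cdot0.006>0.12$.

On $[0.28,0.3]$, $J_3$, $J_4$ and $J_5$, the integrand is at least $0$, $-0.058$, $-0.126$ and $-0.192$. These intervals contribute at least $-0.042$. Thus
\[
-\Re W_l(1+i\tau)\ge0.12-0.042-0.044>0.03 .
\]
This completes the proof of part i of Proposition \ref{Prop:symbol}.

\subsection{Higher harmonics at $s=0$}

At $s=0$, formula \eqref{I} becomes
\[
I=(1+A-B)(1-\cos l\theta_1)+(1-A+B)(1-\cos l\theta_2)-(1-A-B)(1-\cos l\alpha).
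\]
For $l=3$, since $\frac\pi3<\alpha<\frac\pi2$,
\[
I\ge-4(1-A-B)\sin\tfrac{3\theta_1}2\sin\tfrac{3\theta_2}2\cos\tfrac{3\alpha}2>0 .
\]
For $l\ge5$, let $\chi=1-\cos l\theta_1$. Since $|\cos l\alpha-\cos l\theta_2|\le\sqrt{2\chi}$,
\[
I\ge(\tfrac12+A-B)\chi-(1-A-B)^2 .
\]
We have $\int_0^\Theta(1-\cos l\theta)\,d\theta\ge(\Theta-\frac15)_+$, and $A-B$ decreases. By \eqref{layer}, we may replace $\chi$ by $\one_{\theta_1\ge1/5}$, and hence by $\one_{q\ge0.25}$. There are three ranges.
\begin{itemize}
\item For $q\le0.25$, $(1-A-B)^2\le(\frac{23}6)^2q^3$. This contributes at least $-0.055$.
\item On $J_2,\dots,J_5$, the integrand is at least $p_0-0.53-(2-p_0)^2$, hence at least $0.72$, $0.53$, $0.35$, $0.18$. This contributes at least $0.18$.
\item For $q\ge0.45$, the integrand is at least $\frac12-0.74$. This contributes at least $-0.083$.
\end{itemize}
The total is positive, so $W_l(0)<0$. Proposition \ref{Prop:symbol} is proved. \qed

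\section{Proof of Theorem \ref{Thm:Inst}}\label{Sec:Inst}

Write $f/f_*=\kappa(t)(1+h)+o$, with $h$ even and $o$ odd in $k$. Then $o$ is bounded, $|h|\le M$, and $|h|\le\eps_0$ for $|k|\ge K$. The operator $\cQ$ commutes with $k\mapsto-k$, and $F$ is even. So the odd part of \eqref{WKE} is
\begin{equation}\label{odd}
\partial_to=\kappa(t)|k|^{3/4}\big(Lo+2\cQ[h,o]\big).
\end{equation}
Set $E=\|o\|_{H_{11/8}}^2=\cI[f]/2\pi$ and $D=\|o\|^2_{H_1}$. The momentum is $P=2\pi\int|k|^{-9/4}k\,o\,d\lambda$.

\medskip\noindent{\bf Step 1: $E$ and $D$ are bounded on $[0,T]$.}
A bounded function in $H_\sigma$ lies in $H_{\sigma'}$ for $0<\sigma'\le\sigma$. This applies to $o(0)\in H_{11/8}$. By \eqref{odd}, $|o(t)-o(0)|\le C\min(1,|k|^{3/4})$, so $o$ is bounded in $H_{1/2}$. If $o$ is bounded in $H_\sigma$ with $\sigma\le1$, then $o(t)-o(0)$ is bounded in $H_{\sigma+3/4}$, by \eqref{bil}. Applying this with $\sigma=\frac12$ and then with $\sigma=1$ proves the claim. In particular, $E$ is absolutely continuous and
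\[
E'=2\kappa\,\av{o,Lo+2\cQ[h,o]}_{H_1}.
\]

\medskip\noindent{\bf Step 2: The momentum is conserved.}
Let $R^-$ be the odd part of the function $R$ in \eqref{cQ}. It is bounded in $L^\infty\cap H_1$, uniformly in $t$ and $b$. So $|k|^{-1/2}R^-$ is bounded in $L^1(d\lambda)$. We may therefore change variables in each term of \eqref{cQ}, and obtain
\[
P'=2\pi\iint|k|^{-3/2}k\,R^-(k)\,(1-\zeta_1-\zeta_2)\,d\lambda\,d\mu=0 .
\]
The integrability at $k=\infty$ is where the bound $f\le M\kappa f_*$ is essential.

\medskip\noindent{\bf Step 3: Dissipation.}
Apply Plancherel's theorem to $o/|k|$ in the variables $(\log|k|,\theta)$. Only odd harmonics occur, so Proposition \ref{Prop:symbol} gives $\av{o,Lo}_{H_1}\le-cD$.

By \eqref{bil}, the part $h\one_{|k|\ge K}$ of $h$ contributes at most $C\eps_0D$ to $\av{o,\cQ[h,o]}_{H_1}$. For the part $h\one_{|k|<K}$, let $K_1=\Gamma K$ with $\Gamma\ge2$, and split the triads according to the size of the top.
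\begin{itemize}
\item Triads whose top is at most $K_1$ contribute at most $CM\|o\one_{|k|\le K_1}\|_{H_1}^2\le CMK_1^{3/4}E$.
\item If the top exceeds $K_1$, only the smaller leg can lie in $\{|k|<K\}$, and then $q<1/\Gamma$. Since $\mu(q<1/\Gamma)\le C\Gamma^{-1/4}$, these triads contribute at most $CM\Gamma^{-1/4}D$.
\end{itemize}
Fix $\eps_0$ small, and then $\Gamma=\Gamma(M)$ large. We obtain
\begin{equation}\label{energy}
E'\le\kappa\big(-cD+C_MK^{3/4}E\big).
\end{equation}

\medskip\noindent{\bf Step 4: Conclusion.}
For any $\rho>0$, the Cauchy--Schwarz inequality on $\{|k|<\rho\}$ and on $\{|k|>\rho\}$ gives
\[
|P|\le2\pi\int|k|^{-5/4}|o|\,d\lambda\le C\big(\rho^{1/8}E^{1/2}+\rho^{-1/4}D^{1/2}\big).
\]
Optimizing in $\rho$, we get $|P|^6\le CE^2D$. Together with \eqref{energy} and Step 2, this yields
\[
(E^3)'\le\kappa\big(-c'|P[f_0]|^6+3C_MK^{3/4}E^3\big).
\]
Integrate this inequality for as long as $t\le T$ and $3C_MK^{3/4}\int_0^t\kappa\le1$. Since $E\ge0$, we find that $|P[f_0]|^6\int_0^t\kappa\le CE(0)^3$. This is \eqref{lifespan}. \qed

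\section{Estimates on angular profiles}\label{Sec:Apriori}

From now on $\Phi=\Phi(\theta)$, and $\av\cdot$ is the mean over $\TT$. Collecting terms in \eqref{cQ}, with the help of the average over orientations, we find $\cQ[\Phi]=G[\Phi]-\Phi N[\Phi]$, where
\begin{align*}
G[\Phi]&=\int\big[\Phi(\theta\pm\theta_1)\Phi(\theta\mp\theta_2)+A\Phi(\theta\pm\theta_1)\Phi(\theta\pm\alpha)+B\Phi(\theta\pm\theta_2)\Phi(\theta\pm\alpha)\big]d\mu,\\
N[\Phi]&=\int\big[\Phi(\theta\pm\alpha)+A\Phi(\theta\pm\theta_2)+B\Phi(\theta\pm\theta_1)\big]d\mu .
\end{align*}
The three terms of $G$ correspond to $\theta$ being the direction of the top, of $k_1$, and of $k_2$. By translation invariance, for any test function $g$,
\begin{equation}\label{test}
\av{g\,\cQ[\Phi]}=\int\big\langle\Phi_2(\Phi_1-A\Phi)(g-g_1)+B\Phi\Phi_1(g_2-g_1)\big\rangle\,d\mu .
\end{equation}
In particular, $\av{G[\Phi]}=\av{\Phi N[\Phi]}$.

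By Lemma \ref{Lem:dens} and H\"older's inequality, $G$ is a bounded quadratic map from $L^{10}(\TT)$ to $C(\TT)$, and the convolution $N$ is compact between the same spaces. Moreover, if the direction of one wave of the triad is fixed, then for any $S\subset\TT$,
\begin{equation}\label{small}
\mu\{\text{the direction of another wave of the triad lies in }S\}\le C|S|^{1/5}.
\end{equation}

\subsection{A priori bounds}

For $\eps\ge0$, consider the problem
\begin{equation}\label{eps}
G[\Phi]+\eps=\Phi\,(N[\Phi]+\eps),\qquad\Phi\in C(\TT),\quad\Phi\ge0,\quad\av\Phi=1 .
\end{equation}

\begin{lemma}\label{Lem:positive}
Solutions of \eqref{eps} are strictly positive.
\end{lemma}

\begin{proof}
This is clear if $\eps>0$, so let $\eps=0$. If two directions of a triad lie in the open set $O=\{\Phi>0\}$, then $G>0$ at the third direction, which therefore lies in $O$.

Suppose that $(\theta_*,\theta_*+2\eta)\subset O$ and $\theta_*\notin O$. Pick $b<b'$ with $\theta_1(b')<\eta$ and $u:=\alpha(b)-\alpha(b')<\eta$. The points $\theta_*+u$ and $\theta_*+u+\theta_1(b')$ lie in $O$. Hence so does $\theta_*+u+\alpha(b')=\theta_*+\alpha(b)$. Since $\theta_*+\theta_1(b)\in O$ as well, we get $\theta_*\in O$, a contradiction.
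\end{proof}

\begin{proposition}\label{Prop:apriori}
There are constants $c_1,C_1>0$, independent of $\eps\ge0$, such that every solution of \eqref{eps} satisfies $N[\Phi]\ge c_1$ and $\Phi\le C_1$.
\end{proposition}

\begin{proof}
All constants below are independent of $\eps$ and $\Phi$.

\medskip\noindent{\bf Step 1: $\Phi$ is not small almost everywhere.}
Divide \eqref{eps} by $\Phi$ and take the mean. Since $\av{1/\Phi}\ge1$, we obtain the entropy inequality
\[
\int\Big\langle\frac{\Phi_1\Phi_2}\Phi+A\frac{\Phi\Phi_2}{\Phi_1}+B\frac{\Phi\Phi_1}{\Phi_2}\Big\rangle d\mu\le\int(1+A+B)\,d\mu .
\]
The expression in angle brackets is at least each of $2\sqrt A\,\Phi_2$, $2\sqrt B\,\Phi_1$ and $2\sqrt{AB}\,\Phi$. Let $S=\{\Phi>\delta\}$, so that $\av{\Phi\one_S}\ge1-\delta$. Keep only the triads with exactly one direction in $S$, and on each use the lower bound involving that direction. By \eqref{small},
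\[
\int\big(2\sqrt A+2\sqrt B+2\sqrt{AB}-1-A-B\big)d\mu\le C\big(\delta+|S|^{1/5}\big).
\]
The numbers $1$, $A^{1/4}=a^{23/24}$ and $B^{1/4}=b^{23/24}$ are the sides of a nondegenerate triangle, because $\frac{23}{24}<1$. By Heron's formula, the integrand on the left is $16$ times the square of its area. So the left side is a positive constant. Fixing $\delta$ small, we conclude that $|S|\ge c$.

\medskip\noindent{\bf Step 2: Spreading.}
Suppose that a short arc $\Omega$ centered at $\theta_*$ contains a set $S'$ of measure at least $c$ on which $\Phi>\delta$. The ordered pairs of points of $S'$ at distance at least $c/4$ have measure at least $c^2/2$. Each such pair gives the directions of the top and of $k_1$ in a triad with $\theta_1\le|\Omega|$. For half of them, the direction of $k_2$ lies in the arc $\Omega'$ of length $C\sqrt{|\Omega|}$ centered at $\theta_*+\frac\pi2$. The third term of $G$ then gives $\int_{\Omega'}G[\delta\one_{S'}]\ge c'$.

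Since $G[\delta\one_{S'}]\le C$, it follows that $G[\Phi]\ge c''$ on a subset of $\Omega'$ of measure at least $c''$. Now $\av{N[\Phi]}\le C$, and $\Phi\ge\min(1,G/N)$ by \eqref{eps}. So $\Omega'$ has the same property as $\Omega$, with smaller constants.

By Step 1 we can start from an arc of any fixed small length, and then repeat the argument three times. After decreasing $\delta$ and $c$, we obtain four arcs of length at most $\frac\pi8$, with equally spaced centers, each meeting $S=\{\Phi>\delta\}$ in measure at least $c$. For every $\theta$, the points of $S$ whose distance to $\theta$ lies in $[\frac c4,\frac{5\pi}{16}]$ then have measure at least $c/2$. The ranges of $\theta_1$ and $\theta_2$ together cover $(0,\frac\pi2)$, so Lemma \ref{Lem:dens} gives
\begin{equation}\label{spread}
\int\big[A\one_S(\theta\pm\theta_2)+B\one_S(\theta\pm\theta_1)\big]d\mu\ge c_2>0\qquad\text{for all }\theta .
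\end{equation}
In particular, $N[\Phi]\ge c_1:=c_2\delta$.

\medskip\noindent{\bf Step 3: Uniform integrability.}
Take $g=\log\Phi$ in \eqref{test}. Since $\cQ[\Phi]=\eps(\Phi-1)$, we get
\[
\int\av{T_A+T_B}\,d\mu\ge0,\qquad T_A=\Phi_2(\Phi_1-A\Phi)\log\frac\Phi{\Phi_1},\qquad T_B=B\Phi\Phi_1\log\frac{\Phi_2}{\Phi_1}.
\]
The term $T_A$ is positive only if $A\Phi<\Phi_1<\Phi$, and $A\ge0.07$. So $T_A\le Cb\,\Phi\Phi_2$. Also $T_B\le B\Phi\Phi_2\le b\,\Phi\Phi_2$. The image of $b\,d\mu$ under $\theta_2$ has a bounded density. Thus the positive parts of $T_A$ and $T_B$ have bounded integrals, and therefore so do their negative parts.

Let $\Lambda\ge30\Lambda_0$, and fix $\theta$ with $\Phi(\theta)>\Lambda$.
\begin{itemize}
\item If the top has direction $\theta$, $\Phi_2>\delta$ and $\Phi_1\le\Lambda_0$, then $-T_A\ge\frac12A\delta\,\Phi(\theta)\log(\Lambda/\Lambda_0)$.
\item If $k_1$ has direction $\theta$, the direction of the top is in $S$, and $\Phi_2\le\Lambda_0$, then $-T_B\ge B\delta\,\Phi(\theta)\log(\Lambda/\Lambda_0)$.
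\end{itemize}
By \eqref{small}, the conditions involving $\Lambda_0$ exclude a set of triads of measure at most $C\Lambda_0^{-1/5}$. Fix $\Lambda_0$ so that this is less than $c_2/2$. Then \eqref{spread} yields
\begin{equation}\label{ui}
\av{\Phi\one_{\Phi>\Lambda}}\le C/\log(\Lambda/\Lambda_0).
\end{equation}

\medskip\noindent{\bf Step 4: The upper bound.}
Let $\Phi$ attain its maximum $\bar\Phi\ge1$ at $\theta$. By \eqref{eps}, $G\ge\bar\Phi N$ at that point. Split $G=G_<+G_>$ and $N=N_<+N_>$ according to whether $b\le b_0$ or $b>b_0$. For small $b_0$, \eqref{spread} gives $N_>\ge c_1/2$.

In $G_<$, bound the factors $\Phi(\theta\pm\theta_1)$ in the first two terms, and $\Phi(\theta\pm\alpha)$ in the third, by $\bar\Phi$. By Lemma \ref{Lem:dens},
\[
G_<-\bar\Phi N_<\le\bar\Phi\int_{b\le b_0}(1-A+B)\Phi(\theta\pm\theta_2)\,d\mu\le Cb_0^{5/6}\bar\Phi .
\]
Each term of $G_>$ contains a factor $\Phi(\theta\pm\theta_j)$, and the densities of $\theta_1,\theta_2$ are bounded on $\{b>b_0\}$. Splitting that factor at the level $\Lambda$ gives
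\[
G_>\le C(b_0)\,\bar\Phi\,\av{\Phi\one_{\Phi>\Lambda}}+C\Lambda\|\Phi\|_{L^5},\qquad\|\Phi\|_{L^5}\le C\bar\Phi^{4/5}.
\]
Choose $b_0$ small, and then $\Lambda$ large using \eqref{ui}. We arrive at $\frac14c_1\bar\Phi\le C\Lambda\bar\Phi^{4/5}$, which bounds $\bar\Phi$.
\end{proof}

\subsection{Compactness of the gain term}

The next lemma is a qualitative form of the smoothing of curved three-webs; see Christ \cite{Ch} for quantitative results. We include a short proof, based on the standard double use of the Cauchy--Schwarz inequality.

\begin{lemma}\label{Lem:compact}
$G$ maps bounded subsets of $L^{10}(\TT)$ to precompact subsets of $L^{10}(\TT)$.
\end{lemma}

\begin{proof}
Let $\Phi^j$ be bounded in $L^{10}$. Then $G[\Phi^j]$ is bounded in $L^\infty$, and we may assume that it has a weak-$*$ limit $G^\infty$. Put $g^j=G[\Phi^j]-G^\infty$. It suffices to show that $\av{g^jG[\Phi^j]}\to0$. Indeed, then $g^j\to0$ in $L^2$, hence in $L^{10}$.

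By Lemma \ref{Lem:dens}, at the cost of a uniformly small error we may restrict $b$ to a compact subinterval of $(0,\frac12)$. Fix one term of $G$ and one orientation. The two factors are evaluated at $\vartheta=\theta+\beta(b)$ and $\vartheta'=\theta+\beta'(b)$, where $\beta,\beta'$ are, up to sign, two of $\theta_1,\theta_2,\alpha$, and their difference is, up to sign, the third. In the variables $\vartheta,\vartheta'$, the pairing is $\av{\Phi^j,\mathcal T_j\Phi^j}$. Here $\mathcal T_j$ has kernel $g^j(\Theta(\vartheta,\vartheta'))\,\omega(\vartheta'-\vartheta)$, the weight $\omega$ is bounded, and $\theta=\Theta(\vartheta,\vartheta')$ is analytic. We have
\begin{equation}\label{trace}
\|\mathcal T_j\|_{L^2\to L^2}^4\le\operatorname{tr}(\mathcal T_j^*\mathcal T_j)^2=\int\prod_{r,r'=1}^2g^j\big(\Theta(\vartheta_r,\vartheta'_{r'})\big)\,\omega(\vartheta'_{r'}-\vartheta_r)\,d\vartheta_1d\vartheta_2d\vartheta_1'd\vartheta_2' .
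\end{equation}

Consider the map sending $(\vartheta_1,\vartheta_2,\vartheta_1',\vartheta_2')$ to the four values of $\Theta$. Its Jacobian is a nonvanishing multiple of $u_{11}u_{22}-u_{12}u_{21}$, where $u_{rr'}=u(\vartheta'_{r'}-\vartheta_r)$ and
\[
u=\frac{\partial_\vartheta\Theta}{\partial_{\vartheta'}\Theta}=-\frac{d\beta'/db}{d\beta/db}.
\]
If the Jacobian vanished on a set of positive measure, it would vanish identically by analyticity. Then $\log|u|$ would be affine in $\vartheta'-\vartheta$, hence bounded for $b\in(0,\frac12)$. This is false in all three cases: $d\theta_1/d\theta_2$ and $d\theta_1/d\alpha$ tend to $0$ as $b\to0$, and $d\alpha/d\theta_2$ tends to $0$ as $b\to\frac12$.

So the right side of \eqref{trace} is the integral of $g^j\otimes g^j\otimes g^j\otimes g^j$ against a fixed function in $L^1(\TT^4)$. It tends to zero, since $g^j$ converges weak-$*$ to zero.
\end{proof}

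\section{Proof of Theorem \ref{Thm:Aniso}}\label{Sec:Aniso}

We use the fixed point index of compact maps on closed convex sets \cite{Am,GD}. It is normalized, additive and invariant under compact homotopies without fixed points on the boundary. It does not change when the ambient set is replaced by a closed convex subset containing the range of the map. In a Banach space it is the Leray--Schauder degree, which is multiplicative on products.

Let $X$ be the affine space of even functions in $L^{10}(\TT)$ with mean $1$, and let $X'$ consist of its $\pi$-periodic elements. Let $X_+$ and $X'_+$ be their convex subsets of nonnegative functions. With the constants of Proposition \ref{Prop:apriori}, set
\[
U=\big\{\Phi\in X_+:\ \min N[\Phi]>c_1/2,\ \av{\Phi^{10}}^{1/10}<2C_1\big\}.
\]
This set is bounded and relatively open in $X_+$, and it contains the constant $1$. For $\Phi\in\overline U$, define
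\[
\cF_\eps(\Phi)=\frac{\Psi}{\av\Psi},\qquad\Psi=\frac{G[\Phi]+\eps}{N[\Phi]+\eps},\qquad\cF_\infty(\Phi)=1 .
\]
The mean $\av\Psi$ is bounded below, since $\av G=\av{\Phi N}\ge c_1/2$. By Lemma \ref{Lem:compact}, $\cF$ is a compact homotopy from $[0,\infty]\times\overline U$ to $X_+$. It preserves $\pi$-periodicity.

\medskip\noindent{\bf Step 1: The total index.}
A fixed point of $\cF_\eps$ is continuous and satisfies $\av\Psi\,\Phi(N+\eps)=G+\eps$. Taking the mean gives $\av\Psi=1$. So it solves \eqref{eps}, and it lies in $U$ by Proposition \ref{Prop:apriori}. By homotopy invariance, $\cF_0$ has index $1$ on $U$ in $X_+$, and index $1$ on $U\cap X'$ in $X_+'$.

\medskip\noindent{\bf Step 2: The index of the isotropic solution.}
Suppose that $\Phi=1$ is the only fixed point of $\cF_0$. Put $\bar p=\int p_0\,d\mu=G[1]=N[1]$. For $\Phi$ near $1$ in $X$, both $G[\Phi]$ and $N[\Phi]$ are uniformly close to $\bar p$. So $\cF_0$ is smooth and compact on a neighborhood of $1$ in $X$, and maps it into $X_+$. By Step 1, the fixed point $1$ has index $1$ both in $X$ and in $X'$.

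Let $Y$ be the closed span in $L^{10}$ of the functions $\cos l\theta$ with $l$ odd, so that $X=X'+Y$. Let $\pi'$ and $\pi_Y$ be the two projections. The derivative $\mathcal K=D\cF_0(1)$ is compact and equals $\mathrm{Id}+L/\bar p$. It multiplies $\cos l\theta$ by $1+W_l(0)/\bar p$. By Proposition \ref{Prop:symbol}, the restriction of $\mathcal K$ to $Y$ has exactly one eigenvalue greater than $1$, which is simple, and $1$ is not an eigenvalue. So $\mathrm{Id}-\mathcal K$ is invertible on $Y$ and has degree $-1$.

For $\Phi'\in X'$ near $1$, small $u\in Y$, and $r\in[0,1]$, consider the homotopy
\[
(\Phi',u)\mapsto\Big(\pi'\cF_0(\Phi'+ru),\ (1-r)\mathcal Ku+r\pi_Y\cF_0(\Phi'+u)\Big).
\]
Since $\cF_0$ preserves $X'$,
\[
\pi_Y\cF_0(\Phi'+u)=\mathcal Ku+O\big((\|\Phi'-1\|+\|u\|)\,\|u\|\big).
\]
So a fixed point of the homotopy near $(1,0)$ has $u=0$, and then $\Phi'=1$. At $r=1$ the homotopy is $\cF_0$. At $r=0$ it is the product of $\cF_0|_{X'}$ and $\mathcal K|_Y$. The indices of $1$ in $X$ and in $X'$ therefore have opposite signs, a contradiction.

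\medskip
Hence \eqref{eps} with $\eps=0$ has an even solution $\Phi\not\equiv1$. It has mean $1$, so it is not constant, and it is strictly positive by Lemma \ref{Lem:positive}. Finally $Q[f_*\Phi]=c_*|k|^{-7/2}\cQ[\Phi]=0$, and the integrals converge absolutely because $\Phi$ is bounded and $\mu$ is finite. \qed

\begin{remark}\label{Rem:flux}
Taking $g=\one_{|k|>\rho}$ on the right side of \eqref{weak} shows that the energy flux of $f_*\Phi$ through the circle $|k|=\rho$ is a positive multiple of
\[
\int\Big(a\log\frac1a+b\log\frac1b\Big)\av{\Phi_1\Phi_2-m\Phi\Phi_2-n\Phi\Phi_1}\,d\mu .
\]
It does not depend on $\rho$, and it is positive for $\Phi=1$. Its sign for the profile constructed above remains open.
\end{remark}

\end{document}
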